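\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\title{Controlling the Muskat problem towards rest:\\ geometric condition and minimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Exact controllability is studied for the gravity-driven one-phase Muskat problem without surface tension, in any dimension, the control being a source in an open subset $\omega$ of the fluid. Although the equation is parabolic, the answer is a geometric condition of hyperbolic type. Let $T_\omega$ be the longest time that a point of the initial surface needs to fall vertically into $\omega$, at the speed of free seepage. If $T>T_\omega$, a smooth initial graph of any size can be steered exactly to rest in time $T$ without violating the Rayleigh--Taylor condition, and the whole reachable set is identified. If $T\leq T_\omega$, even local controllability to trajectories fails, however large the controls are. The proof combines a linear description of the dynamics by quadrature identities, a sweeping argument, Runge approximation and a stability estimate for free boundaries.
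\end{abstract}

\section{Introduction}\label{intro}

We study whether a heavy fluid in a porous medium can be brought to rest by pumping. The motion obeys the one-phase Muskat problem without surface tension,
\begin{equation}\label{syst}
\begin{gathered}
-\Delta p=f\ \text{ in } D_{\eta(t)},\qquad p=0\ \text{ on }\Gamma_{\eta(t)},\qquad p+y\ \text{ bounded},\\
\partial_t\eta=-1-N\cdot\nabla p\ \text{ on }\Gamma_{\eta(t)} .
\end{gathered}
\end{equation}
Here $x\in\T^d=(\R/2\pi\mathbb Z)^d$, with $d\geq1$, is the horizontal variable and $y\in\R$ is the height. The fluid occupies $D_\eta=\{y<\eta(x)\}$, its surface is the graph $\Gamma_\eta$, and $N=(-\nabla_x\eta,1)$. By Darcy's law the velocity is $-\nabla(p+y)$, so that fluid moved by gravity alone falls at unit speed. The upward unit vector is denoted by $e$.

The wells form a nonempty bounded open set $\omega\subset\T^d\times\R$. A \emph{control} is a smooth function $f$ with compact support in $[0,T]\times\omega$. A state $\eta\in C^\infty(\T^d)$ is \emph{admissible} if the wells are submerged, i.e., $\overline\omega\subset D_\eta$.

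By a solution of \eqref{syst} we mean a smooth solution that is admissible at all times. It is \emph{stable} if it satisfies the Rayleigh--Taylor condition $N\cdot\nabla p<0$, that is, $\partial_t\eta>-1$. A stable solution is the only solution with its initial state and its control (Lemma~\ref{l-unique}).

For $f=0$, system \eqref{syst} reads $\partial_t\eta+G(\eta)\eta=0$, where $G(\eta)$ is the Dirichlet-to-Neumann operator. It is also called the Hele-Shaw equation, and its states of rest are the constants. For $\eta_0\in H^s(\T^d)$ with $s>1+d/2$, it has a unique local solution, continuous in time with values in $H^s$ and smooth for $t>0$ \cite{AMS}; see also \cite{NP}. In particular, smooth data give solutions that are smooth up to $t=0$. We refer to \cite{DGN,STT} for global solutions.

To our knowledge, the exact controllability of \eqref{syst} has remained open, even near rest. The known exact results for related free surfaces are local and rely on surface tension: see \cite{ABH} for water waves, and \cite{GM} for the Stefan problem, where the case of zero surface tension is raised as an open problem. Without surface tension, the linearization of \eqref{syst} at rest is the half-heat equation $\partial_t\eta+\sqrt{-\Delta_x}\,\eta=0$. Its dissipation is just too weak for the usual parabolic methods. On the circle, it is not null controllable in any time by a forcing that vanishes on an interval \cite{Koenig}; see also \cite{MZ}.

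Another line of work concerns the integrable structure of Hele-Shaw flows. Richardson \cite{Richardson} found that harmonic moments depend linearly on the sources. This can be expressed through the time integral of the pressure \cite{EJ,G85} or through the Schwarz potential \cite{Lundberg}, and external fields can be included \cite{EE}. Hence one can move inside a family of quadrature domains by tuning point sources and multipoles \cite{MPT}, or prescribe the moments for a short time \cite{RW}. These results do not tell whether a given surface can be driven to a given target.

Two objects will answer this question. Let
$$
b(x)=\sup\{y\ \mid\ (x,y)\in\omega\}\in[-\infty,+\infty)
$$
be the top of the wells over $x$. It is lower semicontinuous. The \emph{falling time} of an admissible state is
\begin{equation}\label{e-time}
T_\omega(\eta)=\max_{x\in\T^d}\big(\eta(x)-b(x)\big)\in(0,+\infty].
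\end{equation}
It is finite if and only if every vertical line meets $\omega$. In that case, we let $\mathcal Q_\omega$ be the set of admissible $\eta$ for which there is $V\in C^\infty(\overline{D_\eta})$ such that
\begin{equation}\label{e-Q}
V=|\nabla V|=0\ \text{ on }\Gamma_\eta,\qquad \Delta V=1\ \text{ near }\{b(x)\leq y\leq\eta(x)\}.
\end{equation}
In other words, the Schwarz potential of the surface continues down to the wells. Every admissible constant $h$ belongs to $\mathcal Q_\omega$, with $V=(h-y)^2/2$.

We prove that $T_\omega$ is the minimal time of exact controllability, for data of any size, and that after this time the reachable set is $\mathcal Q_\omega$. Vertical lines thus play the part that rays play for the wave equation \cite{BLR}. Positive minimal times are known for some linear parabolic equations, such as the Grushin equation \cite{BCG}. Here the exact value is obtained for a quasilinear free boundary problem.

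The paper is organized as follows. Section~\ref{mainsec} states the two theorems and outlines the control strategy. Section~\ref{sec_quad} introduces quadrature graphs, on which the dynamics is linear, and proves their stability. Sections~\ref{sec_proof1} and~\ref{sec_proof2} contain the proofs of Theorems~\ref{thm1} and~\ref{thm2}.

\section{Main results}\label{mainsec}

Theorem~\ref{thm1} treats times larger than the falling time, and Theorem~\ref{thm2} treats all the other cases. Each statement is followed by an outline of its proof.

\subsection{First main result: beyond the falling time}

\begin{theorem}[Global exact controllability]\label{thm1}
Let $\eta_0$ be admissible and assume that
\begin{equation}\label{hyp_T}
T>T_\omega(\eta_0).
\end{equation}
Then the set of states to which \eqref{syst} can be steered from $\eta_0$ in time $T$ is exactly $\mathcal Q_\omega$. Each of them is reached by a stable solution, with a control that vanishes near $t=0$ and $t=T$.

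In particular, $\eta_0$ can be steered in time $T$ to any admissible constant, and to the final state $\hat\eta(T)$ of any solution $\hat\eta$ such that $T>T_\omega(\hat\eta(0))$.
\end{theorem}

\begin{remark}[Meaning of the assumption]
The set $\omega$ need not be connected or separate the fluid, and its volume may be arbitrarily small. For a horizontal layer of wells at depth $H$, the threshold can be guessed from the linearized equation. The Fourier mode $k$ of the surface decays like $e^{-|k|t}$, while the wells act on it with a weight $e^{-|k|H}$.
\end{remark}

\begin{remark}[Less regular data]
Every state of $\mathcal Q_\omega$ can also be reached from any $\eta_0\in H^s(\T^d)$, $s>1+d/2$, that satisfies $\overline\omega\subset D_{\eta_0}$ and \eqref{hyp_T}. Indeed, a short uncontrolled evolution makes the state smooth and preserves both conditions.
\end{remark}

The strategy is set in the frame that falls at unit speed. There the surface rises, and so do the wells. Certain surfaces, which we call quadrature graphs, are described by a smooth density $m$ supported strictly inside the fluid. For them, \eqref{syst} says that $\partial_tm$ equals the control plus a fixed term.

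\paragraph{Step 1: reaching a quadrature graph.}
We let the system evolve freely for a short time. The surface becomes a quadrature graph, with a density supported below, or just above, the place where the initial surface was.

\paragraph{Step 2: matching the densities.}
A density is determined only up to a Laplacian. We use this freedom to sweep the deep part of the difference between the initial and final densities into a thin layer around the initial surface. By \eqref{hyp_T}, every point where the difference then sits is visited by a well, and the well cancels it as it passes.

\paragraph{Step 3: tracking a path of graphs.}
The intermediate densities of Step 2 need not correspond to any surface. We add a correction that travels with the wells and vanishes at both ends. Runge approximation lets us choose it so that the surface exists and stays close to a prescribed rising path. The final state is not affected, hence it is reached exactly.

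\paragraph{Step 4: no other state is reachable.}
For any solution, the time integral of the pressure provides a function $V$ as in \eqref{e-Q}.

\subsection{Second main result: short times and arbitrary wells}

The next statement includes the case where some vertical line misses $\omega$. Then $T_\omega=+\infty$, and the obstruction holds for every $T$.

\begin{theorem}\label{thm2}
Let $\eta_0$ be admissible and let $T>0$.
\begin{enumerate}
\item Assume that $T\leq T_\omega(\eta_0)$. If $\eta_0$ can be steered to a constant in time $T$, then it is real analytic near every $x_0$ such that $\eta_0(x_0)-b(x_0)\geq T$.
\item Assume that $T\leq T_\omega(\eta_0)$, and let $\hat\eta$ be any solution on $[0,T]$ starting at $\eta_0$. Then every $C^\infty$ neighborhood of $\eta_0$ contains an admissible state that cannot be steered to $\hat\eta(T)$ in time $T$.
\item For every admissible $\eta_1>\eta_0-T$ and every $\eps>0$, there is a stable solution with $\eta(0)=\eta_0$ and $\|\eta(T)-\eta_1\|_{C^1}\leq\eps$.
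\end{enumerate}
\end{theorem}

The first two statements assume neither stability nor a bound on the control, so no large excursion of the system removes the obstruction. They hold because, in the falling frame, a singularity of the initial surface stays where it is until a well reaches it. The third statement follows from Steps 1 and 3. Its inequality $\eta_1>\eta_0-T$ is satisfied by the final state of every stable solution.

\begin{remark}[Other types of control]\label{rem_other}
Two further consequences are proved in Section~\ref{sec_other}.

(a) Let the fluid lie over a smooth bottom $y=b(x)$, and take the flux through the bottom as the control. Every smooth $\eta_0>b$ can be steered to every constant $h>\max b$ in any time $T>\max(\eta_0-b)$. Conversely, if $\eta_0$ can be steered to a constant in time $T$, then it is analytic on $\{\eta_0-b>T\}$.

(b) Let $\eta$ be a smooth solution of $\partial_t\eta+G(\eta)\eta=q$, where $q$ vanishes for $x$ in an open set $U$. If $\eta(T)$ is constant, then $\eta(0)$ is analytic in $U$. Thus the negative result of \cite{Koenig} extends to the nonlinear equation, in any dimension.
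\end{remark}

\section{Quadrature graphs and their stability}\label{sec_quad}

We use some standard elliptic facts without further comment (see \cite{GT}). On a smooth subgraph, the Dirichlet problem with smooth data and a right-hand side of bounded support has a unique bounded solution. It is smooth up to the boundary, and Fourier series in $x$ show that its gradient decays exponentially with depth. If the graph and the data depend smoothly on a parameter, so does the solution, and its derivatives in the parameter are bounded. Families depending on $t$ are always jointly smooth.

\subsection{The falling frame}

Set $z=y+t$ and $X=(x,z)$, and
$$
\zeta=\eta+t,\qquad P(t,x,z)=p(t,x,z-t),\qquad F(t,x,z)=f(t,x,z-t).
$$
As in \cite{STT}, this turns \eqref{syst} into a Hele-Shaw flow without gravity:
\begin{equation}\label{e-fall}
\begin{gathered}
-\Delta P=F\ \text{ in }D_{\zeta(t)},\qquad P=0\ \text{ on }\Gamma_{\zeta(t)},\qquad P+z\ \text{ bounded},\\
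\partial_t\zeta=-N\cdot\nabla P=-|N|^2\partial_zP\ \text{ on }\Gamma_{\zeta(t)}.
\end{gathered}
\end{equation}
Controls now have compact support in the tube
$$
\mathcal T=\{(t,X)\ \mid\ 0\leq t\leq T,\ X\in\omega+te\},
$$
and stability means $\partial_t\zeta>0$. Uncontrolled solutions are stable, by the maximum principle and Hopf's lemma.

Extend $P$ by zero above the surface. Green's formula gives $\partial_t\one_{D_{\zeta}}=\Delta P+F$ in the sense of distributions. Hence $W(t)=\int_0^tP(s)\,ds$ satisfies
\begin{equation}\label{e-W}
\Delta W(t)=\one_{D_{\zeta(t)}}-\one_{D_{\eta_0}}-\int_0^tF(s)\,ds\qquad\text{in }\T^d\times\R .
\end{equation}
The function $W(t)$ is therefore of class $C^1$, and it vanishes for large $z$. This is the classical transformation of Baiocchi type \cite{EJ,G85}. Its version with gravity goes back to Torelli \cite{Torelli}.

\begin{lemma}\label{l-unique}
If two solutions have the same initial state and the same control, and one of them is stable, then they coincide.
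\end{lemma}

\begin{proof}
Assume that $(\zeta,P)$ and $(\zeta',P')$ coincide on $[0,t_*]$, with $t_*<T$. For a short time after $t_*$, both are stable and both pressures are positive in a layer of fixed width under the surface. Take $t>t_*$ close to $t_*$ and put $Z=\int_{t_*}^t(P-P')\,ds$, $D=D_{\zeta(t)}$, $D'=D_{\zeta'(t)}$. Then $\Delta Z=\one_D-\one_{D'}$, with $Z\geq0$ on $D\setminus D'$ and $Z\leq0$ on $D'\setminus D$. Thus $\int|\nabla Z|^2=-\int Z\Delta Z\leq0$, and $D=D'$. The conclusion follows by continuation.
\end{proof}

\subsection{Linear dynamics of the densities}

\begin{definition}\label{d-quad}
A \emph{potential} of $\zeta\in C^\infty(\T^d)$ is a function $V\in C^\infty(\overline{D_\zeta})$ such that $V=|\nabla V|=0$ on $\Gamma_\zeta$, $V-z^2/2$ is bounded, and $m=1-\Delta V$ has bounded support. If $\supp m$ is a compact subset of $D_\zeta$, we say that $m$ is a \emph{density} of $\zeta$ and that $\zeta$ is a \emph{quadrature graph}.
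\end{definition}

For a family of densities over a compact time interval, we require the support in $(t,X)$ to be a compact subset of $\{z<\zeta(t,x)\}$. The potentials then form a smooth family, because $V-z^2/2$ solves a Dirichlet problem.

We record two observations. First, on $\Gamma_\zeta$ the Hessian of a potential is $(\partial_z^2V)\,N\otimes N$. So, if $m$ vanishes on $\Gamma_\zeta$, then
\begin{equation}\label{e-hess}
|N|^2\,\partial_z^2V=1\quad\text{on }\Gamma_\zeta .
\end{equation}
Second, let $\xi$ be smooth, bounded, harmonic for $z\ll0$, and zero in a neighborhood of $\{z\geq\zeta\}$. Replacing $V$ with $V+\xi$, we see that
\begin{equation}\label{e-gauge}
\text{if $m$ is a density of $\zeta$, then so is $m-\Delta\xi$.}
\end{equation}

Given $\eta_0$, we set $z_0=\min\eta_0-2$. We fix a smooth function $\beta(z)$ with $\beta=0$ for $z\geq z_0$ and $\beta=-z$ for $z\leq z_0-1$.

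\begin{lemma}\label{l-linear}
Let $\zeta(t)>z_0$ be a family of graphs with a family of densities $m(t)$ and potentials $V(t)$. If
$$
\partial_tm=\beta''+F,
$$
then $\zeta$ and $P=\partial_tV+\beta$ solve \eqref{e-fall}.
\end{lemma}

\begin{proof}
We have $\Delta P=-\partial_tm+\beta''=-F$, and $P+z$ is bounded. Differentiate in time the identities $V(t,x,\zeta)=0$ and $\partial_zV(t,x,\zeta)=0$. The first gives $P=0$ on the surface. The second gives $\partial_zP+\partial_t\zeta\,\partial_z^2V=0$, which is the last equation of \eqref{e-fall} by \eqref{e-hess}.
\end{proof}

\subsection{Stability with respect to the density}

The following lemma is a version, with a parameter, of Schaeffer's stability theorem for the obstacle problem \cite{Schaeffer}. We give a direct proof, based on a variant of the partial Legendre transform of \cite{KN}. Norms $C^k$ include time derivatives. We fix a smooth function $\theta$ with $\theta=1$ on $(-\infty,2]$ and $\theta=0$ on $[3,+\infty)$.

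\begin{lemma}\label{l-stab}
Let $I$ be a compact interval. Let $\bar\zeta(t)$, $t\in I$, be a family of graphs with potentials $\bar V(t)$, such that $\bar m=1-\Delta\bar V=O\big((\bar\zeta-z)^4\big)$. Let $R$ be such that $|\bar\zeta|<R-1$, and $\bar m=0$ for $z\leq-R+1$. Then there is $C>0$ with the following property, for all small $\delta>0$.

Let $m$ be smooth, supported in $\{-R\leq z\leq\bar\zeta-\delta\}$, with
$$
\|m-\bar m\|_{C^2(\{z\leq\bar\zeta\})}\leq\delta^{3/2}.
$$
Then $m$ is a family of densities for a family of graphs $\zeta$ such that
$$
\|\zeta-\bar\zeta\|_{C^1(I\times\T^d)}\leq C\delta^{3/2}<\delta .
$$
Moreover, $\zeta(t)=\bar\zeta(t)$ whenever $m(t)=\bar m(t)$.
\end{lemma}

\begin{proof}
Extend $\bar V$, and hence $\bar m$, smoothly above the graph, and put
$$
g=\theta\big((z-\bar\zeta)/\delta\big)\,\bar m-m .
$$
This function is supported in $\{|z|\leq R\}$. Since $\bar m$ vanishes to fourth order on the graph, $\|g\|_{C^2}\leq C\delta^{3/2}$. We look for the new potential in the form $\bar V+v$, with $\Delta v=g$.

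\emph{Coordinates.} By \eqref{e-hess}, near the graph we can write $\bar V=\rho^2/2$, with $\rho$ smooth and $\partial_z\rho<0$. We extend $\rho$ from a smaller neighborhood of the graph, so that $\partial_z\rho<0$ everywhere and $\rho=-z$ for $|z|\geq R$. For each $t$ we use the coordinates $(x,r)$, where $r=\rho(t,x,z)$. The closed subgraph becomes $\Pi=\T^d\times[0,+\infty)$. The Laplacian becomes an elliptic operator
$$
L_t=\sum a_{ij}\partial_i\partial_j+\sum a_i\partial_i
$$
with smooth coefficients, equal to the Laplacian for $|r|\geq R$. None of this depends on $\delta$.

Fix $\alpha\in(0,1)$ and consider the Banach spaces
\begin{align*}
\mathcal X&=\{u\in C^{2,\alpha}(\Pi)\ \mid\ u|_{r=0}=0,\ e^{r/2}\nabla u\in C^{1,\alpha}(\Pi)\},\\
\mathcal Y&=\{w\ \mid\ e^{r/2}w\in C^{\alpha}(\Pi)\}.
\end{align*}
The operator $L_t:\mathcal X\to\mathcal Y$ is an isomorphism. Indeed, the maximum principle with the barrier $e^{z/2}$ gives a unique bounded solution. Its gradient is $O(e^{-r/2})$, by Fourier series in $\{r\geq R\}$, because nonzero frequencies have modulus at least $1$. Schauder estimates then show that it belongs to $\mathcal X$. By compactness of $I$, the inverses are uniformly bounded.

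\emph{Fixing the boundary.} For small $u\in\mathcal X$, the map $\Phi(x,r)=(x,r-\partial_ru)$ is a diffeomorphism from $\Pi$ onto $\{r\geq-\partial_ru(x,0)\}$. Define $v$ on this set by
$$
v\circ\Phi=u-\tfrac12(\partial_ru)^2 .
$$
The differential of the right-hand side is $\nabla_xu\cdot dx+\partial_ru\;d(r-\partial_ru)$. Therefore
\begin{equation}\label{e-leg}
(\nabla v)\circ\Phi=\nabla u,\qquad
(\partial_i\partial_jv)\circ\Phi=\partial_i\partial_ju+\frac{\partial_i\partial_ru\ \partial_j\partial_ru}{1-\partial_r^2u}.
\end{equation}
At $r=0$ we have $u=0$ and $\nabla_xu=0$. So, on the boundary of $\Phi(\Pi)$,
$$
v=-r^2/2,\qquad \nabla_xv=0,\qquad \partial_rv=-r .
$$
Thus $\bar V+v=r^2/2+v$ vanishes there together with its gradient, whatever $u$ is.

\emph{Solving the equation.} By \eqref{e-leg}, the equation $L_tv=g$ is equivalent to $\mathcal F(t,u)=0$, where
$$
\mathcal F(t,u)=\sum(a_{ij}\circ\Phi)\Big(\partial_i\partial_ju+\frac{\partial_i\partial_ru\ \partial_j\partial_ru}{1-\partial_r^2u}\Big)+\sum(a_i\circ\Phi)\,\partial_iu-g\circ\Phi .
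$$
No third derivative of $u$ appears. Hence, for $u$ in a fixed small ball of $\mathcal X$, the map $\mathcal F$ is smooth with values in $\mathcal Y$. It satisfies $\mathcal F(t,0)=-g(t)|_\Pi$ and
$$
\|\partial_u\mathcal F(t,u)-L_t\|_{\mathcal X\to\mathcal Y}+\|\partial_t\mathcal F(t,u)\|_{\mathcal Y}\leq C\big(\|u\|_{\mathcal X}+\|g\|_{C^2}\big).
$$
For small $\delta$, the map $u\mapsto u-L_t^{-1}\mathcal F(t,u)$ is then a contraction of a ball independent of $t$ and $\delta$. Its fixed point $u(t)$ is smooth in $t$ with values in $\mathcal X$, by the implicit function theorem, and
$$
\|u(t)\|_{\mathcal X}+\|\partial_tu(t)\|_{\mathcal X}\leq C\delta^{3/2}.
$$
The equation $\mathcal F=0$ is elliptic at $u(t)$ and has smooth coefficients. By Schauder theory, $u(t)$ is smooth up to the boundary, uniformly in $t$. By induction the same holds for each $\partial_t^ku$, which solves the linearized Dirichlet problem with smooth data. So $u$ is jointly smooth.

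\emph{Conclusion.} Define $\zeta$ by $\rho(t,x,\zeta(t,x))=-\partial_ru(t,x,0)$. The bound on $\zeta-\bar\zeta$ follows from the bound on $u$. Since $|\zeta-\bar\zeta|<\delta$, we have $\Delta(\bar V+v)=1-\bar m+g=1-m$ in $D_\zeta$, and $m$ is supported in $D_\zeta$. Hence $\bar V+v$ is a potential of $\zeta$ with density $m$. Finally, if $m(t)=\bar m(t)$, then $g(t)=0$ on $\Pi$ and $u(t)=0$.
\end{proof}

\subsection{Tracking by a travelling correction}

We now show that any family of sources becomes a family of densities after a correction carried by the wells. Runge approximation was used to construct quadrature domains in \cite{G83}, and to move fluid interfaces in \cite{GH}.

\begin{proposition}\label{p-track}
Let $I=[t_0,T]\subset[0,T]$, and let $J=\{t_0\}$ or $J=\{t_0,T\}$. Let $\bar\zeta(t)$, $t\in I$, be a family of graphs with $\overline\omega+te\subset D_{\bar\zeta(t)}$. Let $m$ be smooth, with compact support in $\{t\in I,\ z<\bar\zeta\}$. Assume that $m(t)$ is a density of $\bar\zeta(t)$ for $t$ near $J$.

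Then, for every $\eps>0$, there exist a smooth function $\nu$ with compact support in $\mathcal T\cap\{t\in I\}$, and a family of graphs $\zeta$ with densities $m+\nu$, such that $\|\zeta-\bar\zeta\|_{C^1}\leq\eps$. Moreover, $\nu=0$ and $\zeta=\bar\zeta$ for $t$ near $J$.
\end{proposition}

\begin{proof}
\emph{An approximate density.} Put $s=\bar\zeta-z$. For $c=c(t,x)$ and $j\geq2$,
$$
\Delta(c\,s^j)=j(j-1)|N|^2c\,s^{j-2}+O(s^{j-1}).
$$
We can thus choose $c_2,\ldots,c_5$ successively so that $A=\sum_{j=2}^5c_js^j$ satisfies $\Delta A=1+O(s^4)$. We modify $A$ away from the graph, so that $A=z^2/2$ for $z\ll0$.

For $t$ near $J$, let $V(t)$ be the potential associated with $m(t)$. Let $\lambda(t)$ be a cutoff supported in that neighborhood and equal to $1$ near $J$. Then $\bar V=\lambda V+(1-\lambda)A$ satisfies the assumptions of Lemma~\ref{l-stab}, and $\bar m=m$ for $t$ near $J$. We take $R$ so large that $\supp m$ and $\mathcal T$ also lie in $\{z>-R+1\}$.

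Let $\delta$ be so small that $s>3\delta$ on $\supp m$ and on $\mathcal T\cap\{t\in I\}$. Put $\bar m_\delta=(1-\theta(s/\delta))\,\bar m$. Then
\begin{equation}\label{e-trunc}
\|\bar m_\delta-\bar m\|_{C^2(\{z\leq\bar\zeta\})}\leq C\delta^2 .
\end{equation}
The difference $E=\bar m_\delta-m$ is supported in $\{-R+1\leq z\leq\bar\zeta-2\delta\}$, and it vanishes for $t$ near $J$.

\emph{Runge approximation.} Let $O\subset\T^d\times\R$ be open and connected, and let $B\subset O$ be a ball. Then
\begin{equation}\label{e-runge}
\Delta C_c^\infty(O)+C_c^\infty(B)\ \text{ is dense in }C_c^\infty(O)\text{ for the }C^2\text{ norm}.
\end{equation}
Indeed, a continuous linear form that annihilates this subspace is a harmonic function in $O$ vanishing in $B$. It is therefore zero, and the Hahn--Banach theorem applies.

Given $t_1\in I\setminus J$, take $O=\{-R<z<\bar\zeta(t_1)-3\delta/2\}$ and a ball $B$ with $\overline B\subset\omega+t_1e$. For $t$ in a small closed neighborhood $I_1$ of $t_1$ in $I\setminus J$, the supports of the $E(t)$ lie in a fixed compact subset of $O$, and
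$$
O\subset\{z<\bar\zeta(t)-\delta\},\qquad \overline B\subset\omega+te .
$$
On $I_1\times O$, the function $E$ is a $C^2$ limit of finite sums $\sum\kappa_k(t)\varphi_k(X)$ with $\varphi_k\in C_c^\infty(O)$. We apply \eqref{e-runge} to each $\varphi_k$. Finitely many such intervals cover the support of $E$ in time. We glue the approximations with a fixed partition of unity in $t$, which commutes with $\Delta$. This gives smooth functions $\xi$ and $\nu$ such that
\begin{equation}\label{e-approx}
\|E-\Delta\xi-\nu\|_{C^2}\leq\delta^2 .
\end{equation}
Both vanish for $t$ near $J$, the function $\xi$ is supported in $\{-R\leq z\leq\bar\zeta-\delta\}$, and $\nu$ has compact support in $\mathcal T$.

\emph{Conclusion.} By \eqref{e-trunc} and \eqref{e-approx}, Lemma~\ref{l-stab} applies to $m+\nu+\Delta\xi$ when $\delta$ is small. Note that $\xi$ and $\nu$ may be very large, but the constants of that lemma do not depend on them. We obtain graphs $\zeta$ with $\|\zeta-\bar\zeta\|_{C^1}<\delta$, equal to $\bar\zeta$ for $t$ near $J$. By \eqref{e-gauge}, $m+\nu$ is also a family of densities for $\zeta$. It remains to take $\delta\leq\eps$.
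\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec_proof1}

In Steps 1 to 3 we fix a target $\eta_1\in\mathcal Q_\omega$ and set $\zeta_1=\eta_1+T$. By \eqref{hyp_T} and admissibility,
\begin{equation}\label{e-order}
\eta_0-T<b<\eta_1 .
\end{equation}

\subsection{Proof of Step 1}

\subsubsection*{Step 1.1: the initial arc}

Let $\zeta^-=\eta^-+t$ be the uncontrolled solution starting at $\eta_0$, defined for small times. The next lemma does not use \eqref{hyp_T}.

\begin{lemma}\label{l-free}
Let $t_0>0$ be small, and let $\sigma>0$ satisfy $\eta_0+\sigma<\zeta^-(t_0)$. There is a smooth function $m_0$, with compact support in $\{z\leq\eta_0+\sigma\}$, such that $m_0+t\beta''$ is a density of $\zeta^-(t)$ for $t\in[t_0,2t_0]$.
\end{lemma}

\begin{proof}
Let $W$ be associated with $\zeta^-$ as in \eqref{e-W}. Since $\zeta^-$ increases, $W(t)$ vanishes above $\Gamma_{\zeta^-(t)}$. Being $C^1$, it vanishes on this graph together with its gradient.

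In $D_{\zeta^-(t_0)}$, the function $z^2/2-W(t_0)$ has Laplacian $\one_{D_{\eta_0}}$, so it is smooth off $\Gamma_{\eta_0}$. Choose a function $Q$, smooth off $\Gamma_{\eta_0}$, which coincides with it near $\Gamma_{\eta_0}$, vanishes for $z\geq\eta_0+\sigma$, and equals $z^2/2$ for $z\ll0$. Then $m_0=\one_{D_{\eta_0}}-\Delta Q$ is smooth and has the required support.

Put $V^-(t)=W(t)+Q-t\beta$. By \eqref{e-W}, $\Delta V^-(t)=1-m_0-t\beta''$ in $D_{\zeta^-(t)}$. Moreover, $V^-(t)$ has zero Cauchy data on the surface, and $V^-(t)-z^2/2$ is bounded. By elliptic regularity, $V^-(t)$ is smooth up to the surface.
\end{proof}

\subsubsection*{Step 1.2: the final arc}

Translate the function $V$ of \eqref{e-Q} by $Te$, and modify it at great depth so that it equals $z^2/2$ there. Since $b$ is bounded below by \eqref{e-order}, this can be done without affecting \eqref{e-Q}. We obtain a potential $V_1$ of $\zeta_1$ whose density satisfies
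\begin{equation}\label{e-m1}
\supp m_1\subset\{z<b(x)+T\}.
\end{equation}
Apply Lemma~\ref{l-stab} to the constant family $(\zeta_1,V_1)$, with parameter $s\in[-1,0]$, and to $m=m_1+\kappa s\beta''$. Here $\delta$ is fixed first, and then $\kappa>0$ is taken small. Setting $t=T+\kappa s$, we get graphs $\zeta^+(t)=\eta^+(t)+t$ with densities $m_1+(t-T)\beta''$, and $\zeta^+(T)=\zeta_1$. By Lemma~\ref{l-linear}, $\zeta^+$ is an uncontrolled solution near $t=T$. In particular, it is stable.

\subsubsection*{Step 1.3: a rising path between the two arcs}

Let $\ell(t)=\eta_0+(t/T)(\eta_1-\eta_0)$. These states are admissible, and $\partial_t\ell>-1$ by \eqref{e-order}. For small $\eps>0$, choose a smooth $\gamma:[0,+\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,\eps]$, with $|t\gamma'(t)|\leq\eps$. A slowly varying function of $\log t$ will do. Set
\begin{equation}\label{e-path}
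\bar\eta=\ell+\gamma(t)\,(\eta^--\ell)+\gamma(T-t)\,(\eta^+-\ell),\qquad\bar\zeta=\bar\eta+t .
\end{equation}
We have $\eta^--\ell=O(t)$ and $\eta^+-\ell=O(T-t)$. Hence $\bar\eta=\ell+O(\eps)$, and $\partial_t\bar\eta$ is, up to $O(\eps)$, a convex combination of $\partial_t\ell$ and $\partial_t\eta^\pm$. For small $\eps$, the path $\bar\eta$ is thus admissible and $\partial_t\bar\zeta>0$. It coincides with $\eta^-$ near $t=0$ and with $\eta^+$ near $t=T$.

\subsection{Proof of Step 2}

By \eqref{hyp_T} and admissibility, there is $\sigma_0\in(0,1)$ such that $b<\eta_0-\sigma_0$ and $\eta_0+\sigma_0<b+T$. Consider the compact set
$$
K=\{|z-\eta_0|\leq\sigma_0\}\ \cup\ \big(\supp m_1\cap\{z\geq\eta_0\}\big).
$$
By \eqref{e-m1}, each $(x,z)\in K$ satisfies $b(x)<z<b(x)+T$. So there is $(x,y)\in\omega$ with $0<z-y<T$. In other words, the wells visit $(x,z)$ at some time in $(0,T)$.

We can therefore cover $K$ with finitely many open sets $O_j$, and find nontrivial compact intervals $I_j\subset(0,T)$, such that $\overline{O_j}\subset\omega+te$ for all $t\in I_j$. Take $\psi_j\in C_c^\infty(O_j)$ with $\sum\psi_j=1$ on $K$, and smooth functions $\kappa_j(t)$ supported in $I_j$ with $\int\kappa_j=1$.

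Next, choose $t_0>0$ so small that $[0,2t_0]$ meets no $I_j$ and $\bar\zeta=\zeta^-$ on $[0,2t_0]$. Take $\sigma\leq\sigma_0$, $m_0$ and $V^-$ from Lemma~\ref{l-free}. The difference to be produced by the control is
$$
n=m_1-m_0-T\beta'' .
$$
It need not be supported in $K$, and we now sweep it there. Since $\zeta^-(t_0)<\zeta_1$, the function
$$
\phi=V^-(t_0)-V_1-(T-t_0)(\beta+z)
$$
is defined on $D_{\zeta^-(t_0)}$. It is smooth and bounded there, and $\Delta\phi=n$. Let $\chi$ be a cutoff equal to $1$ for $z\leq\eta_0-\sigma$ and to $0$ for $z\geq\eta_0$, and put
$$
\mu=n-\Delta(\chi\phi).
$$
This function vanishes for $z<\eta_0-\sigma$ and equals $m_1$ for $z>\eta_0+\sigma$. Hence $\supp\mu\subset K$. Define
$$
F_*(t,X)=\sum_j\kappa_j(t)\,\psi_j(X)\,\mu(X),\qquad
m(t)=m_0+t\beta''+\int_0^tF_*(s)\,ds .
$$
The function $F_*$ has compact support in $\mathcal T$, and $\int_0^TF_*\,dt=\mu$. On $[t_0,T]$, the family $m$ has the following properties.
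\begin{itemize}
\item Its support is a compact subset of $\{z<\bar\zeta\}$. Indeed, $\bar\zeta$ increases and $F_*(s)$ is supported in $\omega+se\subset D_{\bar\zeta(s)}$.
\item For $t$ near $t_0$, $m(t)=m_0+t\beta''$ is a density of $\zeta^-(t)=\bar\zeta(t)$.
\item For $t$ near $T$, $m(t)=m_1+(t-T)\beta''-\Delta(\chi\phi)$. By Step 1.2 and \eqref{e-gauge}, this is a density of $\zeta^+(t)=\bar\zeta(t)$.
\end{itemize}

\subsection{Proof of Step 3}

These three properties are the assumptions of Proposition~\ref{p-track} with $J=\{t_0,T\}$. It provides a correction $\nu$ and graphs $\zeta$ with densities $m+\nu$. We take $\zeta$ so close to $\bar\zeta$ in $C^1$ that $\partial_t\zeta>0$ and $\zeta-t$ is admissible. By Lemma~\ref{l-linear}, $\zeta$ solves \eqref{e-fall} on $[t_0,T]$ with the control
$$
F=F_*+\partial_t\nu,
$$
which has compact support in $\mathcal T$.

Near $t_0$, we have $F=0$ and $\zeta=\zeta^-$. So the solution extends smoothly to $[0,t_0]$ by $\zeta^-$, with zero control. Near $T$, we have $F=0$ and $\zeta=\zeta^+$. In the original frame, we have constructed a stable solution with $\eta(0)=\eta_0$ and $\eta(T)=\eta_1$.

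\subsection{Proof of Step 4}

Let $\eta$ be any solution on $[0,T]$ starting at $\eta_0$, stable or not. By \eqref{hyp_T}, the closed set
$$
S=\overline{D_{\eta_0}}\ \cup\ \supp\int_0^TF(s)\,ds
$$
is disjoint from the closed set $S'=\{z\geq b+T\}$. By admissibility, $S'$ contains $\{z\geq\zeta(T)\}$.

By \eqref{e-W}, $W(T)$ is thus harmonic in the connected set $\{z>\zeta(T)\}$. It vanishes for large $z$, hence in all of this set. Being $C^1$, it has zero Cauchy data on $\Gamma_{\zeta(T)}$. Moreover $\Delta W(T)=1$ in $D_{\zeta(T)}\setminus S$, so that $W(T)$ is smooth there, up to the surface. Multiply $W(T)$ by a cutoff equal to $0$ near $S$ and to $1$ near $S'$, and translate it by $-Te$. The result satisfies \eqref{e-Q}, and $\eta(T)\in\mathcal Q_\omega$.

Applied to $\hat\eta$, the same argument gives $\hat\eta(T)\in\mathcal Q_\omega$, whence the last assertion of the theorem. \qed

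\section{Proof of Theorem \ref{thm2}}\label{sec_proof2}

We use the following case of a theorem of Kinderlehrer and Nirenberg \cite{KN}. Let $\Gamma$ be a $C^1$ hypersurface. Assume that, on one side of $\Gamma$, there is a solution of $\Delta Z=-1$ that is $C^2$ up to $\Gamma$ and satisfies $Z=|\nabla Z|=0$ on $\Gamma$. Then $\Gamma$ is real analytic.

\subsection{Proof of the first statement}\label{sec_first}

Assume that $\eta(T)$ is a constant $h$, and put $Z=W(T)-\frac12(h+T-z)_+^2$. By \eqref{e-W},
$$
\Delta Z=-\one_{D_{\eta_0}}-\int_0^TF(s)\,ds,
$$
and $Z=0$ for large $z$.

Let $x_0$ satisfy $\eta_0(x_0)-b(x_0)\geq T$. Since $\omega$ is open, each $(x_0,y)\in\omega$ has $y<b(x_0)$, and so $y+T<\eta_0(x_0)$. Therefore the compact support of $\int_0^TF\,ds$ misses the closed half-line $\{x_0\}\times[\eta_0(x_0),+\infty)$. It then misses a cylinder
$$
\mathcal C=B\times(\eta_0(x_0)-\sigma,+\infty),
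$$
where $\sigma>0$ and $B$ is a ball centered at $x_0$. We shrink $B$ so that the graph of $\eta_0$ over $B$ lies in $\mathcal C$.

In $\mathcal C$ we have $\Delta Z=-\one_{D_{\eta_0}}$. Hence $Z$ is harmonic in the connected set $\mathcal C\cap\{z>\eta_0\}$, and it vanishes there. Since $Z$ is $C^1$, it has zero Cauchy data on the graph. By regularity for the Dirichlet problem, it is smooth up to the graph from below. The theorem quoted above shows that $\eta_0$ is analytic in $B$.

\subsection{Proof of the second statement}

Let $x_0$ achieve the maximum in \eqref{e-time}. Every $C^\infty$ neighborhood of $\eta_0$ contains an admissible $\tilde\eta_0>\eta_0$ that is not analytic in any neighborhood of $x_0$. Assume that a solution $\tilde\eta$ starts at $\tilde\eta_0$ and satisfies $\tilde\eta(T)=\hat\eta(T)$. Subtracting the identities \eqref{e-W} for the two solutions, we see that $Z=\tilde W(T)-\hat W(T)$ satisfies
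$$
\Delta Z=\one_{D_{\eta_0}}-\one_{D_{\tilde\eta_0}}-\int_0^T(\tilde F-\hat F)\,ds .
$$
The half-line $\{x_0\}\times[\tilde\eta_0(x_0),+\infty)$ misses both $\overline{D_{\eta_0}}$ and the support of the last term. The argument of Section~\ref{sec_first} shows that $\tilde\eta_0$ is analytic near $x_0$, which is a contradiction.

\subsection{Proof of the third statement}

Since $\eta_1>\eta_0-T$, we can define $\bar\eta$ by \eqref{e-path} without the last term. This path is admissible, coincides with $\eta^-$ near $t=0$, ends at $\eta_1$, and satisfies $\partial_t\bar\zeta>0$. For small $t_0$, take $m(t)=m_0+t\beta''$ from Lemma~\ref{l-free}, and apply Proposition~\ref{p-track} with $J=\{t_0\}$. As in Step 3, the control $F=\partial_t\nu$ gives a stable solution that starts at $\eta_0$ and is arbitrarily close to $\bar\eta$ in $C^1$. \qed

\subsection{Proof of Remark \ref{rem_other}}\label{sec_other}

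For the positive assertion in (a), apply Theorem~\ref{thm1} with $\omega=\{b-1<y<b\}$. The restriction of $p$ to $\{b<y<\eta\}$ is harmonic, and its Darcy flux through the bottom is the required control.

For the other assertions, note that Section~\ref{sec_first} uses \eqref{e-W} only in the cylinder $\mathcal C$. In case (a), if $\eta_0(x_0)-b(x_0)>T$, a small cylinder stays above the rising bottom $z=b+t$ for all $t\leq T$. In case (b), we take $B\subset U$. In both cases, \eqref{e-W} holds in $\mathcal C$ with $F=0$, and the same argument applies.

\section{Concluding remarks}

We have determined when the one-phase Muskat problem can be driven to rest by submerged sources. The obstruction is carried by the singularities of the Schwarz potential, which sink at unit speed however the surface moves. Once they have all entered the wells, it disappears, and the reachable set depends neither on the initial state nor on the time.

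Our construction gives no estimate of the control, because the Runge approximation is obtained by duality. It keeps the pressure positive near the surface but not necessarily near the wells. The cost as $T$ decreases to $T_\omega$, and the minimal time under the constraint $p\geq0$, remain to be found.

The case of separated wells above an impermeable bottom is not covered by Theorem~\ref{thm1}, although the obstruction of Section~\ref{sec_first} applies to it. It would also be interesting to find the corresponding geometric condition for the two-phase problem, where the pressure is no longer constant on the interface.

\begin{thebibliography}{99}

\bibitem{ABH}
T.~Alazard, P.~Baldi, and D.~Han-Kwan.
Control of water waves.
\emph{J. Eur. Math. Soc.}, 20:657--745, 2018.

\bibitem{AMS}
T.~Alazard, O.~Meyrignac, and D.~Smets.
Lyapunov functions, identities and the Cauchy problem for the Hele-Shaw equation.
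\emph{Comm. Math. Phys.}, 377:1421--1459, 2020.

\bibitem{BLR}
C.~Bardos, G.~Lebeau, and J.~Rauch.
Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary.
\emph{SIAM J. Control Optim.}, 30:1024--1065, 1992.

\bibitem{BCG}
K.~Beauchard, P.~Cannarsa, and R.~Guglielmi.
Null controllability of Grushin-type operators in dimension two.
\emph{J. Eur. Math. Soc.}, 16:67--101, 2014.

\bibitem{DGN}
H.~Dong, F.~Gancedo, and H.~Q. Nguyen.
Global well-posedness for the one-phase Muskat problem.
\emph{Comm. Pure Appl. Math.}, 76:3912--3967, 2023.

\bibitem{EJ}
C.~M. Elliott and V.~Janovsk\'y.
A variational inequality approach to Hele-Shaw flow with a moving boundary.
\emph{Proc. Roy. Soc. Edinburgh Sect. A}, 88:93--107, 1981.

\bibitem{EE}
V.~Entov and P.~Etingof.
On a generalized two-fluid Hele-Shaw flow.
arXiv:math-ph/0504066, 2005.

\bibitem{GM}
B.~Geshkovski and D.~Maity.
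Control of the Stefan problem in a periodic box.
arXiv:2203.03012, 2022.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic Partial Differential Equations of Second Order}.
Springer, 2nd edition, 1983.

\bibitem{GH}
O.~Glass and T.~Horsin.
Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches.
\emph{J. Math. Pures Appl.}, 93:61--90, 2010.

\bibitem{G83}
B.~Gustafsson.
Quadrature identities and the Schottky double.
\emph{Acta Appl. Math.}, 1:209--240, 1983.

\bibitem{G85}
B.~Gustafsson.
Applications of variational inequalities to a moving boundary problem for Hele Shaw flows.
\emph{SIAM J. Math. Anal.}, 16:279--300, 1985.

\bibitem{KN}
D.~Kinderlehrer and L.~Nirenberg.
Regularity in free boundary problems.
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 4:373--391, 1977.

\bibitem{Koenig}
A.~Koenig.
Non-null-controllability of the Grushin operator in 2D.
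\emph{C. R. Math. Acad. Sci. Paris}, 355:1215--1235, 2017.

\bibitem{Lundberg}
E.~Lundberg.
Laplacian growth, elliptic growth, and singularities of the Schwarz potential.
arXiv:1009.5159, 2010.

\bibitem{MZ}
S.~Micu and E.~Zuazua.
On the controllability of a fractional order parabolic equation.
\emph{SIAM J. Control Optim.}, 44:1950--1972, 2006.

\bibitem{MPT}
M.~Mineev-Weinstein, M.~Putinar, and R.~Teodorescu.
Random matrices in 2D, Laplacian growth and operator theory.
arXiv:0805.0049, 2008.

\bibitem{NP}
H.~Q. Nguyen and B.~Pausader.
A paradifferential approach for well-posedness of the Muskat problem.
\emph{Arch. Ration. Mech. Anal.}, 237:35--100, 2020.

\bibitem{Richardson}
S.~Richardson.
Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel.
\emph{J. Fluid Mech.}, 56:609--618, 1972.

\bibitem{RW}
J.~Ross and D.~Witt~Nystr\"om.
The Hele-Shaw flow and moduli of holomorphic discs.
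arXiv:1212.2337, 2012.

\bibitem{Schaeffer}
D.~G. Schaeffer.
A stability theorem for the obstacle problem.
\emph{Adv. Math.}, 17:34--47, 1975.

\bibitem{STT}
R.~Schwab, S.~Tu, and O.~Turanova.
Well-posedness for viscosity solutions of the one-phase Muskat problem in all dimensions.
Preprint, 2024.

\bibitem{Torelli}
A.~Torelli.
Su un problema a frontiera libera di evoluzione.
\emph{Boll. Un. Mat. Ital. (4)}, 11:559--570, 1975.

\end{thebibliography}

\end{document}
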